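\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}

\begin{document}
\title[Global solutions of negative regularity]
{Global solutions of the cubic wave equation with random data of regularity above $-1/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

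\begin{abstract}
Burq and Tzvetkov proved that the defocusing cubic wave equation on $\T^3$ is almost surely globally well-posed for randomized data in $H^s\times H^{s-1}$, $s\geq0$. For the renormalized equation, and data whose Fourier coefficients are bounded by the corresponding power law, we extend this result to $s>-1/4$, with polynomial bounds in time. Every subgaussian randomization is allowed. In particular, the local solutions of Oh, Pocovnicu and Tzvetkov are global in the whole range where these authors constructed them. The proof uses no invariant measure. We apply the energy estimate to a conditional expectation of the solution, with respect to partitions of the probability space whose entropy we control.
\end{abstract}
\maketitle

\section{Introduction}
In \cite{BT1,BT2}, Burq and Tzvetkov solved semi-linear wave equations with random data of super-critical regularity, first locally in time, and then globally by means of a Gibbs measure. In \cite{BT3} they replaced the Gibbs measure by an energy estimate, which works for general randomizations as long as the data are square integrable. Our aim is to obtain global solutions for data which are only distributions.

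Consider the equation
\begin{equation}\label{NLW}
(\partial_t^2-\Delta)u+u^3=0,\qquad u:\R\times\T^3\to\R,
\end{equation}
and set $\cH^s=H^s(\T^3)\times H^{s-1}(\T^3)$. As in \cite{BT3}, the data $(u_0^\omega,u_1^\omega)$ are
\begin{equation}\label{data}
u_i^\omega(x)=\sum_{n\in\Z^3}\Big(\beta_{n,i}(\omega)\,b_{n,i}\cos(n\cdot x)+\gamma_{n,i}(\omega)\,c_{n,i}\sin(n\cdot x)\Big),\qquad i=0,1.
\end{equation}
Here $b_{n,i},c_{n,i}$ are real numbers, and the $\beta_{n,i},\gamma_{n,i}$ are independent, with a common law $\theta$ of variance one such that
\begin{equation}\label{subg}
\int_\R e^{rx}\,d\theta(x)\leq e^{c_\theta r^2},\qquad\forall\,r\in\R .
\end{equation}
The Gaussian and Bernoulli laws are the main examples. Let $S(t)$ be the free wave evolution. The main theorem of \cite{BT3} contains the following statement.

\begin{theorem}[\cite{BT3}]\label{thBT}
Let $0\leq s<1$ and suppose that
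\begin{equation}\label{Hs}
\sum_{n,i}\jb{n}^{2(s-i)}(b_{n,i}^2+c_{n,i}^2)<\infty .
\end{equation}
Then almost surely \eqref{NLW}, \eqref{data} has a unique global solution $u=S(t)(u_0^\omega,u_1^\omega)+\widetilde w$ with $(\widetilde w,\partial_t\widetilde w)\in C(\R;\cH^1)$. The $\cH^1$ norm of $(\widetilde w,\partial_t\widetilde w)$ is $O(\jb{t}^{\max(1,\frac{1-s}{s}+\eps)})$ for every $\eps>0$ if $s>0$, and $O(e^{Ct^2})$ if $s=0$.
\end{theorem}

(The maximum with $1$ is only due to the zero Fourier mode.) The method was extended to higher powers in \cite{OP,SX} and to higher dimensions in \cite{BTT}, where the question of $s<0$ is raised.

For $s<0$ the condition \eqref{Hs} does not suffice to define the square of the data, even up to a constant. If $b_{n,0}=1$ for $n=(2^j,0,0)$ and $n=(2^j+1,0,0)$, $j\geq2$, and all other coefficients vanish, then the coefficient of $\cos x_1$ in the squared partial sums is a random walk. We shall therefore assume that
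\begin{equation}\label{decay}
|b_{n,i}|+|c_{n,i}|\leq A\jb{n}^{i-\alpha},\qquad n\in\Z^3,\quad i=0,1 .
\end{equation}
The data then belong almost surely to $\cH^s$ for all $s<\alpha-3/2$. For $\alpha\leq3/2$ the equation must in general be renormalized (see \cite{OPT}). Let $\pi_N$ be the projector on the frequencies $|n|\leq N$, and let $u^N$ be the global finite energy solution of
\begin{equation}\label{NLWN}
(\partial_t^2-\Delta)u^N+(u^N)^3-m_N(t)u^N=0,\qquad (u^N,\partial_tu^N)|_{t=0}=\pi_N(u_0^\omega,u_1^\omega).
\end{equation}
Set $\cL=\partial_t^2-\Delta+1$. We denote by $z$ the solution of $\cL z=0$ with data \eqref{data}, and we put $z^N=\pi_Nz$.

\begin{definition}
A sequence $(m_N)$ of continuous real functions is admissible if the functions $m_N(t)-3\,\E\|z^N(t)\|_{L^2}^2$ are bounded uniformly in $(N,t)$ and converge locally uniformly as $N\to\infty$.
\end{definition}

The model case is that of a Gaussian $\theta$ with $b_{n,i}=c_{n,i}=\jb n^{i-\alpha}$. One can then take the constants $m_N=3\sum_{|n|\leq N}\jb n^{-2\alpha}-1$. In this case Oh, Pocovnicu and Tzvetkov \cite{OPT} proved that $u^N$ converges on a short random time interval if $5/4<\alpha\leq3/2$. They point to the lack of a bound uniform in $N$ as the obstacle to a global result. Oh, Wang and Zine \cite{OWZ}, building on the work of Bringmann \cite{Br}, extended the local theory to $\alpha>1$, and asked about global well-posedness for the stochastic analogue. At the regularity $\alpha=1$, Bringmann, Deng, Nahmod and Yue \cite{BDNY} constructed global solutions for data distributed according to the Gibbs measure, using its invariance. Without an invariant measure, the closest result known to us is that of Gubinelli, Koch, Oh and Tolomeo \cite{GKOT}. They combine the energy estimate of \cite{BT3} with the $I$-method for a two-dimensional stochastic equation, in which the divergence is logarithmic.

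Here is our main result.

\begin{theorem}\label{main}
Assume \eqref{subg}, and \eqref{decay} with $\alpha>5/4$. Let $(m_N)$ be admissible. Then almost surely $(u^N,\partial_tu^N)$ converges in $C([-T,T];\cH^s)$ for all $T>0$ and all $s<\min(\alpha-\frac32,\frac12)$. The limit is $u=z+w$, where $w$ is the unique global solution of the renormalized equation \eqref{eqw} below such that
$$
(w,\partial_tw)\in C(\R;\cH^{1/2}),\qquad w\in L^4_{\rm loc}(\R\times\T^3).
$$
Furthermore, there exist $\gamma=\gamma(\alpha)$ and $C>0$ such that
\begin{equation}\label{growth}
\E\sup_{|t|\leq T}\|(w(t),\partial_tw(t))\|_{\cH^{1/2}}\leq CT^\gamma,\qquad\forall\,T\geq1.
\end{equation}
\end{theorem}

Thus all the solutions of \cite{OPT} are global. This includes the range $5/4<\alpha\leq4/3$, where their local theory needs a second order expansion.

If \eqref{Hs} holds with $s=0$, then $m_N=0$ is admissible, and the same proof improves the growth bounds of Theorem~\ref{thBT}.

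\begin{theorem}\label{poly}
Assume \eqref{subg}, \eqref{Hs} with $s=0$, and \eqref{decay} with $\alpha>5/4$. Then there exists $\gamma=\gamma(\alpha)$ such that the solution given by Theorem~\ref{thBT} satisfies almost surely
$$
\|(\widetilde w(t),\partial_t\widetilde w(t))\|_{\cH^1}\leq C(\omega)\jb t^{\gamma},\qquad\forall\,t\in\R.
$$
\end{theorem}

It is natural to expect global existence for all $\alpha>1$, and we do not prove this. The restriction $\alpha>5/4$ enters at several places, most seriously in Proposition~\ref{propQ}. We have not tried to optimize $\gamma$, and we do not know whether Theorem~\ref{poly} holds without \eqref{decay}.

Let us describe the proof. The energy of $u-z$ is not a good quantity. Indeed, the low frequencies of $u$ shift the phases of the high ones, which makes $u-z$ large even if no energy is exchanged. Instead, we construct finite $\sigma$-algebras $\cG_1\subset\cG_2\subset\cG_4\subset\cdots$, depending on the solution, and we write
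$$
u=v+\zeta,\qquad v=\sum_{M}\E[u_M\,|\,\cG_M],
$$
where $u_M$ is the part of $u$ at frequency $M$. The $\sigma$-algebras are refined until $\zeta$ satisfies, at all times, the same $L^q$ bounds as a random linear wave. Since $\zeta_M$ has conditional mean zero, the phase shift does not contribute to the energy identity for $v$. The price is that $v(0)\neq0$, and the energy of $v(0)$ is governed by the entropies of the $\cG_M$. The key step is to bound these entropies in terms of the energy of $v$, with a gain at high frequency.

The refinement procedure is a time-dependent version of the energy increment proof of the weak regularity lemma \cite{FK}. Decompositions of a fixed measure into concentrated pieces, at a small cost in entropy, appear in the works of Austin \cite{Au} and Eldan \cite{El}. Our entropy bound is in the spirit of Ruelle's inequality \cite{Ru}. We borrow an integration by parts in time from Oh and Pocovnicu \cite{OP}. The smoothing estimates of the appendix are simple cases of those in \cite{Br,OWZ}, and use the random matrix method of Bourgain \cite{Bo}.

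The paper is organized as follows. In Section~2 we deduce both theorems from a uniform bound on $u^N-z^N$. The $\sigma$-algebras are constructed in Section~3 and their entropy is estimated in Section~4. Section~5 deals with $\zeta$, and Section~6 concludes the proof of the uniform bound. The facts about random series are proved in the appendix.

\medskip
\noindent{\bf Notation.} The torus has measure one. The letters $J,K,L,M$ denote elements of $\{1,2,4,\dots\}$. Set $S_1=\{|n|_\infty\leq1\}$ and $S_M=\{M/2<|n|_\infty\leq M\}$ for $M\geq2$. Let $\Pi_S$ be the Fourier projector on $S\subset\Z^3$. We write $F_M=\Pi_{S_M}F$, with $F_M=0$ for $M<1$, and
$$
F_{\leq M}=\sum_{K\leq M}F_K,\qquad F_{\sim M}=F_{M/2}+F_M+F_{2M},
$$
and similarly $F_{\geq M}$, $F_{>M}$. These projectors are uniformly bounded on $L^p$, $1<p<\infty$. We shall often use that $(F_{\leq L/4}G)_L=(F_{\leq L/4}G_{\sim L})_L$.

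We denote by $\|\cdot\|_p$ the norm of $L^p(\Omega\times\T^3)$, and we set
$$
\jb{F,G}=\E\int_{\T^3}FG\,dx,\qquad \|F\|_{\rm e}^2=\|\partial_tF\|_2^2+\|\jb\nabla F\|_2^2 .
$$
Decreasing $\alpha$ if necessary, we assume that $\kappa=\frac32-\alpha\in(0,\frac14)$. We fix $\sigma,\tau$ and define $\eps,\delta$ by
$$
4\kappa<4\sigma<\tau<1,\qquad \eps=\frac{\tau-4\sigma}4,\qquad\delta=\frac{1-4\kappa}3>\eps .
$$
Finally, $q<\infty$ is a fixed exponent, large in terms of $\kappa,\sigma,\tau$, which serves as a substitute for $\infty$. We write $a+$ and $a-$ for numbers of the form $a\pm O(1/q)$. Implicit constants never depend on $N$ or $T$. We only consider positive times, since the assumptions are invariant under time reversal.

\section{Almost sure global well-posedness for $\alpha>5/4$}
Let $(\omega_j)_{j\geq1}$ be an enumeration of the random variables in \eqref{data}, such that the corresponding frequencies $n_j$ have nondecreasing $|n_j|_\infty$. Then $z^N=\sum_{|n_j|\leq N}\omega_j\varphi_j$, where the real function $\varphi_j$ is a combination of the four exponentials $e^{\pm in_j\cdot x\pm it\jb{n_j}}$ with coefficients $O(\jb{n_j}^{\kappa-3/2})$. With all indices restricted to $|n_j|\leq N$, set
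\begin{equation}\label{defY}
Y_k=\sum_{j_1,\dots,j_k\ {\rm distinct}}\ \prod_{i=1}^k\omega_{j_i}\varphi_{j_i},\qquad
\rho=\sum_j\omega_j^2\varphi_j^2-\frac{m_N+1}3,\qquad\rho'=-2\sum_j\omega_j^3\varphi_j^3 .
\end{equation}
Dropping the index $N$ and writing $u=z+w$, we have $Y_1=z$ and $\cL u=-f$, where
\begin{equation}\label{deff}
f=u^3-(m_N+1)u=w^3+3zw^2+3(Y_2+\rho)w+Y_3+3\rho z+\rho'.
\end{equation}
Let $\mathcal I$ be the inverse of $\cL$ with zero Cauchy data. Put $Z=Y_2+\rho$ and $\Psi=\mathcal I(Y_3+3\rho z+\rho')$. Then
\begin{equation}\label{eqw}
w=-\Psi-\mathcal I\big(w^3+3zw^2+3Zw\big).
\end{equation}
For an interval $I$, let $X(I)$ be the space of $w\in L^4(I\times\T^3)$ such that $(w,\partial_tw)\in C(I;\cH^{1/2})$. On $[0,T]$, we measure $\Xi=(z,Z,\Psi)$ by
$$
\|\Xi\|=\sup_K\Big(K^{-\sigma}\|z_K\|_{L^8_tL^\infty_x}+K^{-2\sigma}\|Z_K\|_{L^8_tL^\infty_x}\Big)+\|\Psi\|_{X([0,T])}.
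$$
By Corollary~\ref{corXi}, the triples $\Xi^N$ converge almost surely. The renormalized equation in Theorem~\ref{main} is \eqref{eqw} with their limit as data. Sections 3--6 are devoted to the following bound.

\begin{proposition}\label{apriori}
There exist $C$ and $\gamma=\gamma(\alpha)$ such that $w^N=u^N-z^N$ satisfies, for all $N$, all $T\geq1$ and all $t\in[0,T]$,
$$
\E\Big(\|w^N(t)\|_{L^4}^4+\|w^N(t)\|_{H^{1/2}}^2+\|w^N(t)\|_{L^6}^2\Big)\leq CT^\gamma .
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
On an interval $I=[t_0,t_1]\subset[0,T]$ of length at most one, set $W=L^4_{t,x}\cap L^2_tH^{1/2}$ and $\cN=L^1_tH^{-1/2}+L^{4/3}_{t,x}$. The Strichartz estimate (see \cite{LS,OPT}) reads
\begin{equation}\label{str}
\|w\|_{X(I)}\les\|(w,\partial_tw)(t_0)\|_{\cH^{1/2}}+\|\cL w\|_{\cN}.
\end{equation}
We have $\|w_1w_2w_3\|_\cN\leq\prod\|w_i\|_{L^4}$, and we claim that
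\begin{equation}\label{nonlin}
\begin{aligned}
\|zw_1w_2\|_\cN&\les\|\Xi\|\big(\|w_1\|_{L^4}\|w_2\|_W+\|w_1\|_W\|w_2\|_{L^4}\big),\\
\|Zw\|_\cN&\les\|\Xi\|\,\|w\|_{L^2_tH^{1/2}} .
\end{aligned}
\end{equation}
Indeed, $z_K(w_1w_2)_{\leq K/4}$ has frequencies of size $K$, so its $L^1_tH^{-1/2}$ norm carries a factor $K^{\sigma-1/2}$. The function $(w_1w_2)_{>K/4}$ is bounded in $L^2_{t,x}$ and gains $K^{-1/2}$ in $L^{4/3}_{t,x}$, hence it gains $K^{-1/4}$ in $L^{8/5}_{t,x}$. Its product with $z_K$ therefore carries a factor $K^{\sigma-1/4}$ in $L^{4/3}_{t,x}$. Likewise $Z_Kw_{\leq K/4}$ and $Z_Kw_{>K/4}$ carry a factor $K^{2\sigma-1/2}$ in $L^1_tH^{-1/2}$. Summing over $K$ gives \eqref{nonlin}.

Let $w,w'\in X([0,T'])$, $T'\leq T$, solve \eqref{eqw} with data $\Xi,\Xi'$, all four norms being at most $R$. We split $[0,T']$ into $C(R,T)$ intervals on which $|I|$, $\|w\|_W$ and $\|w'\|_W$ are small in terms of $R$. Applying \eqref{str} and \eqref{nonlin} to $w-w'+\Psi-\Psi'$ on each of them in turn, we get
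\begin{equation}\label{stab}
\|w-w'\|_{X([0,T'])}\leq C(R,T)\|\Xi-\Xi'\| .
\end{equation}
This gives uniqueness.

Next, \eqref{str}, \eqref{nonlin}, Proposition~\ref{apriori}, Corollary~\ref{corXi} and H\"older's inequality in $\omega$ give $\E\|w^N\|_{X([0,T])}\leq CT^\gamma$, with a larger $\gamma$. By Fatou's lemma,
$$
\E\liminf_{N\to\infty}\|w^N\|_{X([0,T])}\leq CT^\gamma .
$$
Hence for almost every $\omega$ a subsequence of $(w^N)$ is bounded in $X([0,T])$. By \eqref{stab} it converges to a solution $w$ of the limit equation, and \eqref{growth} holds. Finally, the function $T'\mapsto\|w^N-w\|_{X([0,T'])}$ is continuous and vanishes at $0$. As long as it is at most one, \eqref{stab} bounds it by $C(\omega,T)\|\Xi^N-\Xi\|$. Thus the whole sequence converges to $w$. Since $z^N\to z$ in the required topology, this completes the proof of Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{poly}]
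Take $m_N=0$. Set $\widetilde z^N=S(t)\pi_N(u_0^\omega,u_1^\omega)$ and $\widetilde w^N=u^N-\widetilde z^N$. By \eqref{Hs} and Khintchine's inequality, $\|z^N(t)\|_p+\|\widetilde z^N(t)\|_p\leq C_pT$ for $p<\infty$. So $\widetilde w^N$ also satisfies the $L^4$ and $L^6$ bounds of Proposition~\ref{apriori}. Differentiating the energy of $\widetilde w^N$ as in \cite{BT3}, we find
$$
\sup_{[0,T]}\|(\widetilde w^N,\partial_t\widetilde w^N)\|_{\cH^1}\les1+\int_0^T\Big(\|\widetilde z^N\|_{L^6}^3+\|\widetilde z^N\|_{L^{12}}\|\widetilde w^N\|_{L^4}\|\widetilde w^N\|_{L^6}\Big)dt .
$$
The right-hand side has expectation $O(T^\gamma)$. Along a subsequence, $u^N\to u$ in $L^4_{\rm loc}$ almost surely, so $u$ solves \eqref{NLW}. By Fatou's lemma, the bound in expectation passes to $\widetilde w=u-S(t)(u_0^\omega,u_1^\omega)$. By uniqueness in $L^\infty_{\rm loc}\cH^1$ \cite[Proposition~2.1]{BT3}, $u$ is the solution of Theorem~\ref{thBT}. We conclude by the Borel--Cantelli lemma along $T=2^k$, with $\gamma+1$ in place of $\gamma$.
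\end{proof}

\section{Construction of the $\sigma$-algebras}
From now on $N$ and $T\geq1$ are fixed, and we drop the index $N$. Only finitely many $\omega_j$ are involved. The usual energy estimate bounds $(u,\partial_tu)$ in $C([0,T];\cH^1)$ by $C_{N,T}(1+\sum\omega_j^2)$. Therefore
\begin{equation}\label{qual}
(u,\partial_tu)\in C([0,T];L^p(\Omega;\cH^1)),\qquad\forall\,p<\infty .
\end{equation}
This will only be used qualitatively.

The entropy of a finite $\sigma$-algebra $\cG$ is $H(\cG)=-\sum\PP(A)\log\PP(A)$, the sum running over its atoms. We use the seminorms
$$
|F(t)|_M^2=\sum_{L\geq M}L^{-2}\int_{\T^3}\big(|\partial_tF_L(t)|^2+|\jb\nabla F_L(t)|^2\big)dx,
$$
where $F(t)$ stands for the pair $(F(t),\partial_tF(t))$. By \eqref{decay} and Lemma~\ref{drift}, there is $C_1=C_1(A,\theta)\geq1$ such that
\begin{equation}\label{init}
\E\big|\E[u(0)|\cG]\big|_M^2\leq C_1M^{2\kappa-3}H(\cG)
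\end{equation}
for all $M$ and $\cG$. We set $\nu_M=50\,C_1M^{2\kappa-3}$.

\begin{definition}
A random function $F$ with spectrum in $S_L$ is $M$-flat if, for every symmetric set $S\subset S_L$,
$$
\|\Pi_SF\|_q\les M^{\kappa-3/2}(\#S)^{1/2}.
$$
In particular $\|F\|_q\les b_L$, where $b_L=M^\kappa(L/M)^{3/2}$.
\end{definition}

By interpolation, if $F$ is $M$-flat and $\|F\|_2\les\lambda^2/L$ for some $\lambda\geq1$, then
\begin{equation}\label{interp}
\|F\|_{p+}\les(\lambda^2/L)^{2/p}\,b_L^{1-2/p}L^{0+},\qquad2\leq p\leq8 .
\end{equation}

\begin{proposition}\label{code}
There exist finite $\sigma$-algebras $\{\emptyset,\Omega\}=\cG_{1/2}\subset\cG_1\subset\cG_2\subset\cdots$ and, for each $M$, a chain $\cG_{M/2}=\cF_0\subset\cF_1\subset\dots\subset\cF_m=\cG_M$ and times $0\leq t_1\leq\dots\leq t_m\leq T$, with the following properties. Let $\E_{M,t}=\E[\,\cdot\,|\cF_k]$, where $k=\#\{i:t_i\leq t\}$.
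\begin{enumerate}
\item For $t\in[0,T]$ and $L\geq M$, the functions $(1-\E_{M,t})u_L(t)$ and $L^{-1}(1-\E_{M,t})\partial_tu_L(t)$ are $M$-flat.
\item We have
$$
\nu_M\big(H(\cG_M)-H(\cG_{M/2})\big)\leq\sum_{k=1}^m\E\big|\E[u(t_k)|\cF_k]-\E[u(t_k)|\cF_{k-1}]\big|_M^2 .
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\cG_{M/2}$ is constructed, and write $\nu=\nu_M$. By \eqref{qual}, we can choose a finite grid in $[0,T]$, containing $0$ and $T$, such that $\E|u(t)-u(t')|_M^q\leq\nu^{q/2}$ whenever $t,t'$ lie in the same cell. We can also choose $r_*$ such that $r_*^{-q}\,\E|u(t)|_M^{2q}\leq\nu^{q/2}$ on $[0,T]$. Call a test any real linear form $\ell$ on $\cH^1$ with $|\ell(\cdot)|\leq|\cdot|_M$.

We start from $\cF=\cG_{M/2}$ and visit the grid points $t$ in increasing order. Suppose that there are a test $\ell$ and $r\in(0,r_*]$ such that the event
$$
B=\{\xi>r\},\qquad\xi=\ell\big(u(t)-\E[u(t)|\cF]\big),
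$$
has probability $p>\exp(1-r^2/\nu)$. Then we replace $\cF$ by the $\sigma$-algebra $\cF'$ generated by $\cF$ and $B$. We repeat this as long as possible before moving to the next grid point. Since $\E[\xi|\cF']\geq r$ on $B$, each step satisfies
\begin{equation}\label{step}
\nu\big(H(\cF')-H(\cF)\big)\leq\nu p\Big(1+\log\frac1p\Big)\leq pr^2\leq\E\big|\E[u(t)|\cF']-\E[u(t)|\cF]\big|_M^2 .
\end{equation}
At a given $t$, the right-hand sides add up to at most $\E|u(t)|_M^2$, while $pr^2\geq\nu\exp(-r_*^2/\nu)$. So the procedure stops. We call $\cG_M$ the last $\sigma$-algebra, and (2) follows from \eqref{step}.

When we leave a grid point, every test satisfies $\PP(|\xi|>r)\leq2\exp(1-r^2/\nu)$ for $r\leq r_*$. Hence
$$
\E|\xi|^q\leq C_q\nu^{q/2}+r_*^{-q}\E|\xi|^{2q}\les\nu^{q/2}.
$$
By the choice of the grid, this bound persists until the next grid point. For $S\subset S_L$ symmetric and $x\in\T^3$, the forms $F\mapsto\Pi_SF(x)$ and $F\mapsto L^{-1}\Pi_S\partial_tF(x)$ become tests after division by $C(\#S)^{1/2}$. This gives (1) and completes the proof of Proposition~\ref{code}.
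\end{proof}

Write $\E_M=\E[\,\cdot\,|\cG_M]$. The operator $\mathcal PF=\sum_M\E_MF_M$ is an orthogonal projector on $L^2(\Omega\times\T^3)$. It does not depend on $t$ and it commutes with $\cL$. It is also bounded on $L^p(\Omega;H^s)$, $1<p<\infty$, by Stein's inequality \cite{St}
$$
\Big\|\Big(\sum|\E_M\xi_M|^2\Big)^{1/2}\Big\|_{L^p(\Omega)}\leq C_p\Big\|\Big(\sum|\xi_M|^2\Big)^{1/2}\Big\|_{L^p(\Omega)}.
$$
We set
$$
v=\mathcal Pu,\qquad\zeta=u-v,\qquad e=\zeta-z,\qquad Q=f-v^3-3v^2\zeta ,
$$
so that $w=v+e$. The functions $v,\zeta,e$ satisfy \eqref{qual}, which justifies the energy identities below. We introduce the quantities
\begin{gather*}
\mathcal E(t)=\frac12\|v(t)\|_{\rm e}^2+\frac14\|v(t)\|_4^4,\qquad\lambda^4=1+\sup_{[0,T]}\mathcal E,\\
h_M=M^{2\kappa-1}H(\cG_M),\qquad a_M=\sup_{[0,T]}\|\E_MQ_M\|_2 .
\end{gather*}
Since $1-\E_M=(1-\E_M)(1-\E_{M,t})$, the functions $\zeta_M$ and $M^{-1}\partial_t\zeta_M$ are $M$-flat. Together with Khintchine's inequality for $z$, this gives
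\begin{equation}\label{rough}
\|\zeta_M\|_q+\|e_M\|_q+M^{-1}\big(\|\partial_t\zeta_M\|_q+\|\partial_te_M\|_q\big)\les M^\kappa .
\end{equation}
Next, $v$ is almost $\cG_M$-measurable. Indeed, let $y=(1-\E_M)v$. Then $y_L=0$ for $L\leq M$. For $L\geq2M$, the function $y_L=\E_L(1-\E_M)u_L$ is $M$-flat and $\|y_L\|_2\les\lambda^2/L$. For $p<10/3$ the right-hand side of \eqref{interp} is a negative power of $L$. Therefore
\begin{equation}\label{ybound}
\|y\|_2\les\frac{\lambda^2}M,\qquad\|y\|_{\frac83+}^2\les\lambda^3M^{\frac{\kappa-3}2+},\qquad\|y\|_{\frac{16}5}^2\les\lambda^{\frac52}M^{\frac{3\kappa-5}4+}.
\end{equation}

\section{Bounds on the entropy}
The goal of this section is the following statement.

\begin{proposition}\label{entropy}
Let $\beta\in\{0,\eps\}$ and suppose that $a_L\leq aL^{-\beta}$ for all $L$. Then, for all $M$,
$$
h_M\les T(\lambda^4+\lambda^2a)M^{-\beta}.
$$
\end{proposition}

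We begin with some product estimates. Since $(v_{\leq L/8}^3)_L=0$, we have, with $q'$ the conjugate exponent of $q$,
\begin{equation}\label{cube}
\|(v^3)_L\|_{q'}\les\lambda^2\|v_{>L/8}\|_{2+}\les\lambda^4L^{-1+}.
\end{equation}
If $V$ is a fixed linear combination of $v^2$ and of the square of a conditional expectation of $v$, then
\begin{equation}\label{pot}
\|V\|_2\les\lambda^2,\qquad\|\nabla_{t,x}V\|_{4/3}\les\lambda^3,\qquad\|V_K\|_{4/3}\les\lambda^3K^{-1}.
\end{equation}
Hence by \eqref{rough}, if $F$ has spectrum in $S_L$,
\begin{equation}\label{highzeta}
|\jb{F,V\zeta_{\geq4L}}|\leq\sum_{K\geq4L}\|F\|_{4+}\|V_{\sim K}\|_{4/3}\|\zeta_K\|_q\les\lambda^3L^{\kappa-1}\|F\|_{4+}.
\end{equation}
The next lemma says that such a potential couples different shells weakly.

\begin{lemma}\label{cross}
Let $V$ satisfy \eqref{pot}, and let $L\geq M$. Let $F$ be $M$-flat, with spectrum in $S_L$ and $\|F\|_2\les\lambda^2/L$.
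\begin{enumerate}
\item If $G=G_{\leq L/4}$, then $|\jb{F,VG}|\les\lambda^4L^{-\frac32+}b_L^{1/2}\|G\|_q$.
\item If $G$ is $M$-flat with spectrum in $S_{L/2}$, then $|\jb{F,VG}|\les\lambda^4L^{-\frac43+}b_L^{4/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) we may replace $V$ by $V_{\sim L}$, and we use \eqref{pot} and \eqref{interp} with $p=4$.

For (2), consider the contribution of $V_K$, $K\leq2L$. It involves only the frequencies of $F$ and $G$ such that $\big||n|_\infty-L/2\big|\leq K$. There are $O(KL^2)$ of them, so the corresponding parts of $F$ and $G$ have $L^q$ norm $O(b)$, where $b=b_L(K/L)^{1/2}$. Placing $V_K$ in $L^2$ or in $L^{4/3}$, we bound this contribution by
$$
\lambda^4L^{0+}\min\big(bL^{-1},\ b^{3/2}K^{-1}L^{-1/2}\big)\leq\lambda^4L^{0+}\,b^{4/3}(KL)^{-2/3}=\lambda^4L^{-\frac43+}b_L^{4/3}.
$$
There are $O(\log L)$ values of $K$, which proves the lemma.
\end{proof}

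\begin{proof}[Proof of Proposition~\ref{entropy}]
Fix $M$. Let $\bar v=\E_{M/2}v$ if $M\geq2$, and $\bar v=0$ if $M=1$. Set $y=v-\bar v$ and $V=3\bar v^2$. Then
$$
f=\bar v^3+V(u-\bar v)+R,\qquad R=(3\bar v+y)y^2+3(v^2-\bar v^2)\zeta+Q .
$$
Consider $d=(\E_M-\E_{M,t})u$. Since $\bar v$ is $\cG_{M/2}$-measurable, between the times $t_k$ we have
$$
\cL d+Vd=-(\E_M-\E_{M,t})R .
$$
With $V^{(L)}=\min(V,L^2)$, set
$$
\mathcal D=\sum_{L\geq M}L^{-2}\Big(\|d_L\|_{\rm e}^2+\jb{V^{(L)},d_L^2}\Big).
$$
We have $\E|d|_M^2\leq\mathcal D\leq5\,\E|d|_M^2$. The weights $V^{(L)}$ are $\cF_0$-measurable, so the operators $\E[\,\cdot\,|\cF_k]$ are orthogonal projectors for this quadratic form. Consequently, when $\cF_{k-1}$ is replaced by $\cF_k$, the quantity $\mathcal D$ drops by at least the $k$-th term of the sum in Proposition~\ref{code}(2). At $t=0$, before any replacement, \eqref{init} gives $\mathcal D\leq\nu_MH(\cG_M)/10$. Since $\mathcal D$ stays nonnegative, we obtain
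\begin{equation}\label{ruelle}
\nu_M\big(H(\cG_M)-H(\cG_{M/2})\big)\leq\frac{\nu_M}{10}H(\cG_M)+2\sum_{L\geq M}L^{-2}\int_0^T|\Phi_L|\,dt,
\end{equation}
where, with $\psi=\partial_td_L$,
$$
\Phi_L=-\jb{\psi,V(d-d_L)}-\jb{\psi,(V-V^{(L)})d_L}+\tfrac12\jb{\partial_tV^{(L)},d_L^2}-\jb{\psi,R}.
$$
We claim that
\begin{equation}\label{flux}
|\Phi_L|\les\lambda^4M^{-\delta}(L/M)^{15/8}L^{0+}+\lambda^2a_L .
\end{equation}

For $K\geq M$ we have $d_K=\E_M(1-\E_{M,t})u_K=(\E_M-\E_{M,t})v_K$. So $d_K$ and $K^{-1}\partial_td_K$ are $M$-flat, and their $L^2$ norms are $O(\lambda^2/K)$. For $K<M$, the function $d_K=(\E_M-\E_{M,t})\zeta_K$ is $K$-flat. In particular $d_{L/2}$ is $M$-flat and $\|d_{\leq L}\|_q\les b_L$. We also record that $\frac{3\kappa-1}2<-\delta$ and
\begin{equation}\label{powers}
L^{-\frac13}b_L^{\frac43}=M^{-\delta}(L/M)^{\frac53},\qquad L^{-\frac12}b_L^{\frac32}=M^{\frac{3\kappa-1}2}(L/M)^{\frac74}.
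\end{equation}

For the first term of $\Phi_L$, we write $d-d_L=d_{\leq L/4}+d_{L/2}+d_{2L}+\sum_{K\geq4L}d_K$. We apply Lemma~\ref{cross} to each piece, the factor of higher frequency playing the role of $F$. This gives the bound
$$
\lambda^4L\Big(L^{-\frac43+}b_L^{4/3}+b_L\sum_{K\geq L}K^{-\frac32+}b_K^{1/2}\Big)\les\lambda^4\big(L^{-\frac13+}b_L^{4/3}+L^{-\frac12+}b_L^{3/2}\big).
$$
Since $0\leq V-V^{(L)}\leq V^{3/2}/L$ and $|\partial_tV^{(L)}|\leq|\partial_tV|$, the next two terms are bounded by
$$
\lambda^3\big(L^{-1}\|\psi\|_{4+}+\|d_L\|_{4+}\big)\|d_L\|_q\les\lambda^4L^{-\frac12+}b_L^{3/2}.
$$
By \eqref{powers}, these three terms satisfy \eqref{flux}.

We turn to $\jb{\psi,R}$. If $M\geq2$, then \eqref{interp} and \eqref{ybound}, the latter with $M/2$ in place of $M$, give
$$
|\jb{\psi,(3\bar v+y)y^2}|\les\lambda\|\psi\|_8\|y\|_{16/5}^2\les\lambda^4M^{\frac{3\kappa-1}2}(L/M)^{\frac{15}8}L^{0+}.
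$$
If $M=1$, this term is $|\jb{\psi,v^3}|\les\lambda^4L^{3/2+}$, by \eqref{cube}. In both cases $\|v^2-\bar v^2\|_{4/3}\les\lambda\|y\|_2\les\lambda^3/M$. Using this for $\zeta_{\leq2L}$, and \eqref{highzeta} for $\zeta_{\geq4L}$, we get
$$
|\jb{\psi,(v^2-\bar v^2)\zeta}|\les\lambda^3M^{-1}L^\kappa\|\psi\|_{4+}\les\lambda^4M^{\frac{3\kappa-1}2}(L/M)^{\frac54+\kappa}L^{0+}.
$$
Finally, $\psi$ is $\cG_L$-measurable, so $|\jb{\psi,Q}|\les\lambda^2a_L$. This proves \eqref{flux}.

Inserting \eqref{flux} in \eqref{ruelle} and using $\beta<\delta$, we find, with $h_{1/2}=0$,
$$
\tfrac9{10}h_M\leq2^{2\kappa-1}h_{M/2}+CT(\lambda^4+\lambda^2a)M^{-\beta}.
$$
Since $\frac{10}92^{2\kappa-1+\beta}<\frac{10}92^{-1/4}<1$, an induction on $M$ completes the proof of Proposition~\ref{entropy}.
\end{proof}

\section{Bounds on the rough part}
By \eqref{qual}, $\sup_La_L$ is finite. Proposition~\ref{entropy} with $\beta=0$ then shows that $\sup_Mh_M$ is finite. We can therefore define the finite quantities
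$$
B=\sup_M\sup_{[0,T]}M^{1-\sigma}\|e_M\|_2,\qquad\Lambda^4=\lambda^4+B^2+\sup_Mh_M .
$$
Our aim is to bound $\Lambda$ independently of $N$.

We have $\|e_K\|_2\les K^\sigma\min(1,\Lambda^2/K)$ and $\|v_K\|_2\les\Lambda\min(1,\Lambda/K)$. We use $\min(1,x)\leq x^\tau$, and interpolate with \eqref{rough} and with $\|v_K\|_4\les\Lambda$. Since $\tau=4\sigma+4\eps$, we get
\begin{equation}\label{basic}
\|e_K\|_{2+}+\|v_K\|_{2+}\les\Lambda^{1+\tau}K^{-3\sigma-\eps},\qquad\|e_K\|_{4+}\les\Lambda^\tau K^{-\sigma-\eps}.
\end{equation}
In particular $\|e\|_4\les\Lambda^\tau$ and $\|w\|_4\les\Lambda$. Lemma~\ref{moments} also gives
\begin{equation}\label{rho}
\|\rho_K\|_q\les K^{2\kappa},\qquad\|\rho_K\|_{4+}+\|\rho'_K\|_{2}\les K^{-1/4}\leq K^{-\sigma-\eps}.
\end{equation}
By \eqref{deff},
$$
Q=Y_3+3Y_2w+3zG+(3v+e)e^2+3\rho w+\rho',\qquad G=(2v+e)e+\rho .
$$

\begin{proposition}\label{propQ}
We have $\|G_K\|_{2+}\les\Lambda^{1+\tau}K^{-\sigma-\eps}$ and
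\begin{equation}\label{para}
\big\|\big(Q-Y_3-3Y_2w_{\leq L/4}-3zG_{\leq L/4}\big)_L\big\|_2\les\Lambda^{1+\tau}L^{-\eps}.
\end{equation}
Moreover $a_L\les\Lambda^{1+\tau}L^{-\eps}$.
\end{proposition}

\begin{proof}
The first bound follows from \eqref{rough}, \eqref{basic}, \eqref{rho} and
$$
G_K=\big((2v+e)e_{\geq K/2}+(2v+e)_{\sim K}\,e_{\leq K/4}\big)_K+\rho_K .
$$
By Lemma~\ref{moments}, $\|(Y_k)_{\leq4K}\|_q\les K^{k\kappa}$. Hence
$$
\|(Y_2w_{\geq L/2}+zG_{\geq L/2})_L\|_2\les\sum_{K\geq L/2}\big(K^{2\kappa}\|w_K\|_{2+}+K^\kappa\|G_K\|_{2+}\big).
$$
Writing $e^2=e_{\leq L/8}^2+\sum_{K\geq L/4}e_K(e_{\leq K}+e_{\leq K/2})$, we get
$$
\|((3v+e)e^2)_L\|_2\les L^{2\kappa}\|(3v+e)_{\sim L}\|_{2+}+\Lambda\sum_{K\geq L/4}K^\kappa\|e_K\|_{4+}.
$$
Also $\|(\rho w)_L\|_2\les\Lambda\|\rho_{\geq L/2}\|_4+L^{2\kappa}\|w_{\sim L}\|_{2+}$. By \eqref{basic} and \eqref{rho}, all these quantities, as well as $\|\rho'_L\|_2$, are $O(\Lambda^{1+\tau}L^{-\eps})$. This proves \eqref{para}.

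Let now $\psi$ be $\cG_L$-measurable, with spectrum in $S_L$ and $\|\psi\|_2\leq1$. It remains to estimate
$$
\jb{\psi,Y_3+3Y_2w_{\leq L/4}+3Y_1G_{\leq L/4}}.
$$
Here each $Y_k$ may be replaced by $(Y_k)_{\sim L}=Y_k^\flat+Y_k^\sharp$, the decomposition being that of Proposition~\ref{cond} with $\cG=\cG_L$. We have $\jb{\psi,Y_3^\flat}=0$. The terms $Y_2^\flat$ and $Y_1^\flat$ contribute at most
$$
CL^{0+}\sum_{K\leq L/4}(K/L)^{3/2}\big(L^{2\kappa}\|w_K\|_{2+}+L^\kappa\|G_K\|_{2+}\big)\les\Lambda^{1+\tau}L^{-\eps}.
$$
Since $H(\cG_L)\leq\Lambda^4L^{1-2\kappa}$, we have $\|Y_k^\sharp\|_{2-}\les L^{k\kappa}\min(1,\Lambda^2/L)$. Interpolating with $\|Y_k^\sharp\|_q\les L^{k\kappa}$, we get
$$
\|Y_k^\sharp\|_2\les\Lambda^{2\tau}L^{k\kappa-4\sigma-\eps},\qquad\|Y_k^\sharp\|_{4+}\les\Lambda^\tau L^{k\kappa-2\sigma-\eps}.
$$
Thus $Y_3^\sharp$ and $Y_2^\sharp w_{\leq L/4}$ are $O(\Lambda^{1+\tau}L^{-\eps})$ in $L^2$. The same holds for $Y_1^\sharp G_{\leq L/4}$, because $G=G'+G''$ with
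$$
\|G'\|_{4-}=\|(2v+e)e_{\leq L}+\rho\|_{4-}\les\Lambda L^\kappa,\qquad\|G''\|_{2+}=\|(2v+e)e_{>L}\|_{2+}\les\Lambda^{1+\tau}L^{-\sigma-\eps}.
$$
This completes the proof of Proposition~\ref{propQ}.
\end{proof}

Combining Propositions~\ref{entropy} and~\ref{propQ}, we obtain
\begin{equation}\label{hM}
h_M\les T(\lambda^4+\Lambda^{3+\tau})M^{-\eps}.
\end{equation}
We next estimate $B$.

\begin{proposition}\label{propB}
We have $B\les T^2(\lambda^2+\Lambda^{1+\tau})$.
\end{proposition}

\begin{proof}
Fix $M$. We have $\cL e_M=-(1-\E_M)(v^3+3v^2\zeta+Q)_M$, and $e_M$ has the same Cauchy data as $-v_M$. We first remove the two terms for which the oscillations in time are needed. Set
$$
\phi(t)=\sum_{K\leq M^{1/3}/4}w_K(t)\,\mathbf 1_{\{\|w_K(t)\|_{L^2(\T^3)}\leq M^{1/2}\}},\qquad g=-(1-\E_M)\,\mathcal I(Y_3+3Y_2\phi)_M .
$$
We apply Lemmas~\ref{cubic} and~\ref{operator} on intervals of length at most one. With \eqref{basic}, they give
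\begin{equation}\label{g}
\|g(t)\|_{\rm e}\les TM^{\kappa+}\Big(1+\sum_KK^{2\kappa}\sup_{[0,T]}\|w_K\|_{2+}\Big)\les T\Lambda^{1+\tau}M^{\kappa+}.
\end{equation}
The function $\phi$ has $O(M)$ Fourier modes $k$, and $\|\phi\|_{L^2(\T^3)}\les M^{1/2+}$ for every $\omega$. By the Cauchy--Schwarz inequality in $k$ and Lemma~\ref{moments}, for any $s\in\R$,
$$
\|\cos(s\jb\nabla)(Y_2\phi)_M\|_q\les M^{\frac12+}\Big(\sum_k\|\cos(s\jb\nabla)(Y_2\exp(ik\cdot x))_M\|_q^2\Big)^{\frac12}\les M^{1+2\kappa+}.
$$
Using Lemma~\ref{moments} for $Y_3$ as well, we get $\|\partial_tg\|_q\les TM^{1+2\kappa+}$.

Each event removed in the definition of $\phi$ has probability $O(\min(1,\Lambda^4M^{-2}))$, because $\|w_K\|_4\les\Lambda$. Hence by H\"older's inequality and \eqref{basic},
$$
\|w_{\leq M/4}-\phi\|_{2+}\les\Lambda^{1+\tau}\Big(M^{-\tau/2}\log(2M)+\sum_{K>M^{1/3}/4}K^{-3\sigma}\Big)\les\Lambda^{1+\tau}M^{-\sigma}.
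$$
By Proposition~\ref{propQ}, the function $Q'=Q-Y_3-3Y_2\phi$ therefore satisfies $\|Q'_M\|_2\les\Lambda^{1+\tau}M^\kappa$.

Let $r=1+\sup_{[0,T]}\|e_M-g\|_{\rm e}$ and $\psi=(1-\E_M)\partial_t(e_M-g)$. Then $\|\psi\|_2\leq r$ and $\|\psi\|_q\les TM^{1+2\kappa+}$. The linear energy identity gives
$$
r^2\les\lambda^4+T\sup_{[0,T]}|\jb{\psi,v^3+3v^2\zeta+Q'}| .
$$
By \eqref{cube}, $|\jb{\psi,v^3}|\les T\lambda^4M^{2\kappa+}$. By \eqref{rough} and \eqref{highzeta},
$$
|\jb{\psi,v^2\zeta}|\les\lambda^2M^\kappa\|\psi\|_{2+}+\lambda^3M^{\kappa-1}\|\psi\|_{4+}\les T\big(\lambda^2M^{\kappa+}r+\lambda^3r^{1/2}\big).
$$
Finally $|\jb{\psi,Q'}|\les\Lambda^{1+\tau}M^\kappa r$. We deduce that $r\les T^2(\lambda^2+\Lambda^{1+\tau})M^{\kappa+}$. Since $\kappa<\sigma$, this bound and \eqref{g} complete the proof of Proposition~\ref{propB}.
\end{proof}

\section{The energy estimate}
We can now prove Proposition~\ref{apriori}. Since $\cL v=-\mathcal Pf$ and $\mathcal P\partial_tv=\partial_tv$, we have
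$$
\frac{d\mathcal E}{dt}=\jb{\partial_tv,v^3-f}=-\jb{\partial_tv,3v^2\zeta+Q}.
$$
As in \cite{OP}, we move the time derivative to the rough factor:
\begin{equation}\label{energy}
\frac d{dt}\Big(\mathcal E+\jb{v^3,\zeta}\Big)=\sum_M\jb{v^3,\partial_t\zeta_M}-\jb{\partial_tv,Q}.
\end{equation}
By Proposition~\ref{propQ}, \eqref{rough} and \eqref{cube},
$$
|\jb{\partial_tv,Q}|\les\lambda^2\sum_La_L\les\Lambda^{3+\tau},\qquad|\jb{v^3,\zeta}|\les\sum_MM^\kappa\min(\lambda^3,\lambda^4M^{-1+})\les\Lambda^{3+\tau}.
$$
To estimate the sum in \eqref{energy}, fix $M$ and let $\bar v=\E_Mv$, $y=v-\bar v$. Since $\E_M\partial_t\zeta_M=0$, the term $\bar v^3$ does not contribute, and
$$
\jb{v^3,\partial_t\zeta_M}=\sum_{L\geq2M}\jb{y_L,3\bar v^2\partial_t\zeta_M}+\jb{(3\bar v+y)y^2,\partial_t\zeta_M}.
$$
The shell $L=M$, which carries the phase shift described in the introduction, is absent. Lemma~\ref{cross} with $G=M^{-1}\partial_t\zeta_M$, together with \eqref{powers}, bounds the sum over $L$ by $C\lambda^4M^{-\delta+}$. By \eqref{ybound}, the last term is at most
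$$
C\lambda\|y\|_{\frac83+}^2M^{1+\kappa}\les\lambda^4M^{\frac{3\kappa-1}2+}.
$$
We also have the trivial bound $|\jb{v^3,\partial_t\zeta_M}|\les\lambda^3M^{1+\kappa}$. Hence
$$
|\jb{v^3,\partial_t\zeta_M}|\les\lambda^3\min(M^3,\lambda M^{-\eps}).
$$

At $t=0$ we have $v=-e$, so $\|v(0)\|_4^4\les\Lambda^{4\tau}$. By \eqref{decay}, \eqref{init} and \eqref{hM},
$$
\|v_M(0)\|_{\rm e}^2\les\min(M^{2+2\kappa},h_M)\les\min(M^3,T\Lambda^4M^{-\eps}).
$$
For $x\geq1$ we have $\sum_M\min(M^3,xM^{-\eps})\les x^{3/(3+\eps)}$. Integrating \eqref{energy}, we thus find $\eps'\in(0,1-\tau]$, depending only on $\sigma$ and $\tau$, such that
$$
\lambda^4\les T\Lambda^{4-\eps'}.
$$
Together with \eqref{hM} and Proposition~\ref{propB}, this yields
$$
\Lambda^4\les T^4(\lambda^4+\Lambda^{3+\tau})\les T^5\Lambda^{4-\eps'}.
$$
Since $\Lambda$ is finite, we conclude that $\Lambda\les T^{5/\eps'}$, uniformly in $N$.

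It remains to recall that $w=v+e$. We have $\|w\|_4\les\Lambda$, and $v$ is $O(\Lambda^2)$ in $L^2(\Omega;H^1)\subset L^2(\Omega;H^{1/2}\cap L^6)$. Moreover $\|e_K\|_2\leq\Lambda^2K^{\sigma-1}$, and by interpolation with \eqref{rough}, $\|e_K\|_6\les\Lambda^{2/3}K^{\sigma-\frac13+}$. Since $\sigma<1/4$, the function $e$ is also $O(\Lambda^2)$ in $L^2(\Omega;H^{1/2}\cap L^6)$. This completes the proof of Proposition~\ref{apriori}.\qed

\appendix
\section{Random series}
This appendix concerns only the explicit objects \eqref{defY}. All bounds are uniform in $N$ and $t$. We use freely that all the $L^p(\Omega)$ norms, $2\leq p<\infty$, are equivalent on multilinear polynomials of bounded degree in the $\omega_j$ with Hilbert space coefficients. The same holds for polynomials of bounded degree in Gaussian variables.

\subsection{Basic estimates}
\begin{lemma}\label{moments}
Let $p<\infty$ and $k\in\{1,2,3\}$. If $\mathfrak m$ is a Fourier multiplier whose symbol is bounded by one and supported in $|n|\les M$, then $\|\mathfrak mY_k(t)\|_p\les_pM^{k\kappa}$. Moreover, for $2\leq r\leq\infty$,
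$$
\|\rho_M(t)\|_{L^p(\Omega;L^r)}+\|\rho'_M(t)\|_{L^p(\Omega;L^r)}\les_pM^{2\kappa-3/r}.
$$
\end{lemma}

\begin{proof}
Distinct multilinear monomials are orthogonal, and
\begin{equation}\label{conv}
\sum_{l_1+\dots+l_k=n}\ \prod_{i=1}^k\jb{l_i}^{2\kappa-3}\les\jb n^{2k\kappa-3}.
\end{equation}
Hence $\E|\mathfrak mY_k(t,x)|^2\les M^{2k\kappa}$, which gives the first bound.

The $n$-th Fourier coefficients of $\rho$ and $\rho'$ are $O(\jb n^{2\kappa-3})$ in $L^p(\Omega)$. Indeed, each of them has boundedly many terms, except the mean of $\rho$. By admissibility, this mean is $\sum_j(\omega_j^2-1)\|\varphi_j\|_{L^2}^2+O(1)$. We conclude by the Hausdorff--Young inequality.
\end{proof}

\subsection{Smoothing estimates}
We use the following counting bound from \cite{Br}. For $a\in\Z^3$ and $m\in\R$,
$$
\#\big\{l\in\Z^3:\jb l\sim J,\ |\jb{a-l}\pm\jb l-m|\leq1\big\}\les\frac{J^3}{\min(J,\jb a)}.
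$$
To check it for $a\neq0$, compare the left-hand side with a volume, and use the coordinates $r=|\xi|$, $r'=|a-\xi|$, in which $d\xi=2\pi|a|^{-1}rr'\,dr\,dr'$. Here $r\les J$ and $r'\les\max(J,|a|)$, and for fixed $r$ the variable $r'$ lies in an interval of length $O(1)$.

It follows that, for $R\geq1$ and any choice of signs,
\begin{equation}\label{count}
\sum_{\substack{l_1+l_2=a\\ \jb{l_1},\jb{l_2}\geq R}}\frac{\jb{l_1}^{2\kappa-3}\jb{l_2}^{2\kappa-3}}{\jb{m\pm\jb{l_1}\pm\jb{l_2}}^2}\les\sum_{J\gtrsim R}\frac{\max(J,\jb a)^{2\kappa-3}J^{2\kappa}}{\min(J,\jb a)}\les\jb a^{2\kappa-3}R^{2\kappa-1}.
\end{equation}
In the next two lemmas, $I$ is an interval of length at most one.

\begin{lemma}\label{cubic}
We have $\big\|\int_Ie^{\pm it\jb\nabla}(Y_3)_M\,dt\big\|_2\les M^\kappa$.
\end{lemma}

\begin{proof}
The second moment of the $n$-th Fourier coefficient is bounded by
$$
C\sum_\pm\sum_{l_1+l_2+l_3=n}\frac{\prod_i\jb{l_i}^{2\kappa-3}}{\jb{\jb n\pm\jb{l_1}\pm\jb{l_2}\pm\jb{l_3}}^2}.
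$$
By symmetry we may assume that $l_3$ is the smallest frequency. By \eqref{count} with $R=\jb{l_3}$, the sum is at most $C\sum_{l_3}\jb{l_3}^{4\kappa-4}\jb{n-l_3}^{2\kappa-3}$. This is $O(\jb n^{2\kappa-3})$, because $4\kappa-4<-3$. It remains to sum over $n\in S_M$.
\end{proof}

\begin{corollary}\label{corXi}
For $T\geq1$, the triples $\Xi^N$ converge almost surely for the norm of Section~2, and $\E\|\Xi^N\|^4\les T^C$ with an absolute constant $C$.
\end{corollary}

\begin{proof}
The bounds on $z$ and $Z$ follow from Lemma~\ref{moments} and Bernstein's inequality. The proof of the second line of \eqref{nonlin} shows that $(z,\rho)\mapsto\rho z$ is continuous with values in $\cN$, if $\rho$ is measured in $L^2_tH^{1/2}$. So Lemma~\ref{moments} and \eqref{str} control $\mathcal I(3\rho z+\rho')$. The integral in Lemma~\ref{cubic} is $O(\min(M^\kappa,|I|M^{3\kappa}))$ in every $L^p(\Omega;L^2)$. By Kolmogorov's criterion, $(\mathcal IY_3,\partial_t\mathcal IY_3)$ is $O(T)$ in $L^p(\Omega;C([0,T];\cH^{3/4}))$. This controls $\mathcal IY_3$ in $X([0,T])$.

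In the difference between the truncations at $N$ and $N'>N$, each monomial contains a frequency larger than $N$. The same estimates, with $\kappa+\eta<\sigma$ in place of $\kappa$, therefore gain a factor $N^{-\eta}$ in every $L^p(\Omega)$ for the differences of $z$, $Y_2$, $\mathcal IY_3$, $\rho$ and $\rho'$. The only exception is the deterministic part of the mean of $\rho$, which converges by admissibility. The Borel--Cantelli lemma gives the almost sure convergence.
\end{proof}

\begin{lemma}\label{operator}
Let $K\leq M^{1/3}/4$ and $p<\infty$. The operator
$$
\cT[Y_2]:\ \phi\longmapsto\int_Ie^{\pm it\jb\nabla}(Y_2\,\phi_{\leq K})_M\,dt
$$
from $L^2(I\times\T^3)$ to $L^2(\T^3)$ has a norm which is $O(M^{\kappa+}K^{2\kappa})$ in $L^p(\Omega)$.
\end{lemma}

\begin{proof}
By decoupling \cite[Section~6.1]{Ve}, we may replace $Y_2$ by the product of two independent copies of $z$. We split each copy according to the four families of variables in \eqref{data} and the four exponentials in $\varphi_j$. By \eqref{subg}, symmetrization and the comparison principle \cite[Section~4.2]{LT}, we have
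$$
\Big\|\sum s_j\omega_jx_j\Big\|_{L^p(\Omega)}\les\Big\|\sum g_jx_j\Big\|_{L^p(\Omega)}
$$
for vectors $x_j$ of a complex Banach space, scalars $|s_j|\leq1$ and independent standard complex Gaussians $g_j$. It thus suffices to estimate $\cT[z^1z^2]$, where
$$
z^i=\sum_{|l|\leq N}g_l^i\jb l^{\kappa-3/2}\exp\big(\sqrt{-1}\,(l\cdot x\pm_it\jb l)\big),\qquad i=1,2,
$$
and the $g_l^i$ are independent standard complex Gaussians.

Let $R=K^2\leq M$ and $F=z^1_{>R}z^2_{>R}$. In $\cT[z^1z^2-F]$, one factor has frequencies at most $R$, and only the frequencies at most $4M$ of the other contribute. Estimating both in $L^4_tL^\infty_x$, we get the bound $M^{\kappa+}R^\kappa$.

Now let $\cT=\cT[F]$. For deterministic $\phi$, let $\widetilde\phi(m,k)$ be the space-time Fourier transform of $\mathbf 1_I\phi_{\leq K}$. Since $|I|\leq1$, we have $|\widetilde\phi(m',k)|^2\les\int\jb{m-m'}^{-2}|\widetilde\phi(m,k)|^2dm$. By orthogonality and \eqref{count},
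$$
\E\|\cT\phi\|_{L^2}^2\les\sum_{n\in S_M}\sum_k\jb{n-k}^{2\kappa-3}\int|\widetilde\phi(m,k)|^2dm\les M^{2\kappa}\|\phi\|_{L^2}^2 .
$$
So $\E[\cT^*\cT]$ has norm $O(M^{2\kappa})$.

In the variables $(t,k)$, $|k|_\infty\leq K$, the kernel of $\cT^*\cT$ is
$$
\sum_{n\in S_M}e^{\pm i(t'-t)\jb n}\,\overline{\widehat F(t,n-k)}\,\widehat F(t',n-k').
$$
By \eqref{conv}, its component in the fourth Wiener chaos has variance $O(M^3M^{2(4\kappa-3)})=O(M^{8\kappa-3})$. The component in the second chaos is obtained by pairing the two factors $g^1$, or the two factors $g^2$. Its variance is bounded by
$$
C\sum_{|l|,\,|l+k-k'|>R}\jb l^{2\kappa-3}\jb{l+k-k'}^{2\kappa-3}\Big(\sum_{n\in S_M}\jb{n-k-l}^{2\kappa-3}\Big)^2\les M^{4\kappa}R^{4\kappa-3}.
$$
Since $R\leq M$, the Hilbert--Schmidt norm of $\cT^*\cT-\E[\cT^*\cT]$ is $O(K^3M^{2\kappa}R^{2\kappa-3/2})=O(M^{2\kappa}K^{4\kappa})$ in every $L^p(\Omega)$. This completes the proof of Lemma~\ref{operator}.
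\end{proof}

\subsection{Conditioned estimates}
Let $\cG$ be a finite $\sigma$-algebra of events depending on the $\omega_j$, $|n_j|\leq N$. Set
$$
\eta_j=\E[\,\omega_j\,|\,\cG,(\omega_i)_{i<j}\,].
$$
The following bound on the drift by the entropy is standard; the idea goes back to Marton \cite{Ma}.

\begin{lemma}\label{drift}
We have $\sum_j\E\big(\E[\omega_j|\cG]^2\big)\leq\sum_j\E\eta_j^2\leq4c_\theta H(\cG)$.
\end{lemma}

\begin{proof}
The first inequality is Jensen's. On an atom $A$ of $\cG$, the variable $\eta_j$ coincides with a function $\eta_j^A$ of $(\omega_i)_{i<j}$. Integrating the variables one at a time, starting from the last, we get from \eqref{subg}
$$
\E\exp\sum_j\Big(\frac{\eta_j^A\omega_j}{2c_\theta}-\frac{(\eta_j^A)^2}{4c_\theta}\Big)\leq1 .
$$
Jensen's inequality for $\PP(\,\cdot\,|A)$ then gives $\sum_j\E[\eta_j^2|A]\leq-4c_\theta\log\PP(A)$. It remains to average over $A$.
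\end{proof}

\begin{proposition}\label{cond}
Fix $t$, $L$ and $k\in\{1,2,3\}$. We can write $(Y_k)_{\sim L}=Y_k^\flat+Y_k^\sharp$, where
$$
\|Y_k^\sharp\|_q\les L^{k\kappa},\qquad\|Y_k^\sharp\|_{2-}\les H(\cG)^{1/2}L^{k\kappa-\frac32+},\qquad\E[Y_k^\flat|\cG]=0,
$$
and where, for every $K$ and every $\cG$-measurable random function $\psi$,
$$
\|(\psi Y_k^\flat)_K\|_{2-}\les K^{3/2}L^{k\kappa-\frac32+}\|\psi\|_2 .
$$
\end{proposition}

\begin{proof}
Let $Y_{k-1}^{<j}$ be defined as $Y_{k-1}$, but with indices smaller than $j$, and let $Y_0^{<j}=1$. Then
$$
(Y_k)_{\sim L}=\sum_j\omega_jF^j,\qquad F^j=k\,(\varphi_jY_{k-1}^{<j})_{\sim L}.
$$
We set $Y_k^\sharp=\sum_j\eta_jF^j$ and $Y_k^\flat=\sum_j(\omega_j-\eta_j)F^j$. The latter is a sum of martingale differences for the filtration generated by $\cG$ and $(\omega_i)_{i\leq j}$. So $\E[Y_k^\flat|\cG]=0$. By Burkholder's inequality and Lemma~\ref{moments},
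$$
\|Y_k^\flat(x)\|_{L^q(\Omega)}^2\les\sum_j\|F^j(x)\|_{L^{2q}(\Omega)}^2\les\sum_j\E|F^j(x)|^2=\E|(Y_k)_{\sim L}(x)|^2\les L^{2k\kappa}.
$$
The $L^q$ bound on $Y_k^\sharp$ follows by subtraction.

Let $\Gamma=\Gamma(\omega)$ be the best constant in the inequality
$$
\sum_j\jb{n_j}^{2/q}\Big|\int_{\T^3}F^j\chi\Big|^2\leq\Gamma^2\|\chi\|_{L^2}^2,\qquad\chi\in L^2(\T^3).
$$
We claim that $\|\Gamma\|_{L^p(\Omega)}\les_pL^{k\kappa-\frac32+}$ for all $p<\infty$. Consider the indices with $n_j\in S_J$. They contribute only if $J\gtrsim L$. For $k=1$ the claim follows from Bessel's inequality. For $k=2,3$ we use the Rademacher--Menshov argument. The set $\{i<j\}$ is a disjoint union of $O(\log(2J))$ dyadic intervals $P$ contained in $\{i:|n_i|_\infty\leq J\}$. Accordingly, $Y_{k-1}^{<j}$ is a sum of $O(\log(2J))$ terms $\Delta_P$, where $\Delta_P$ collects the monomials of $Y_{k-1}$ whose largest index lies in $P$. By the Cauchy--Schwarz and Bessel inequalities,
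$$
\sum_{n_j\in S_J}\Big|\int F^j\chi\Big|^2\les\log(2J)\sum_P\sum_{n_j\in S_J}\Big|\int\varphi_j\Delta_P\,\chi_{\sim L}\Big|^2\les J^{2\kappa-3+}\|\chi\|_{L^2}^2\sum_P\|\Delta_P\|_{L^\infty}^2 .
$$
By orthogonality and Bernstein's inequality,
$$
\|\Delta_P\|_{L^p(\Omega;L^\infty)}^2\les J^{2(k-2)\kappa+}\sum_{i\in P}\jb{n_i}^{2\kappa-3}.
$$
Each $i$ belongs to $O(\log(2J))$ intervals $P$, so these bounds add up to $O(J^{2(k-1)\kappa+})$. Summing $J^{2k\kappa-3+}$ over $J\gtrsim L$ proves the claim.

By duality, $\|Y_k^\sharp\|_{L^2(\T^3)}\leq\Gamma(\sum\eta_j^2)^{1/2}$. Lemma~\ref{drift} and H\"older's inequality give the $L^{2-}$ bound on $Y_k^\sharp$.

Finally, the variable $U=\sup_j\jb{n_j}^{-1/q}|\omega_j-\eta_j|$ is bounded in every $L^p(\Omega)$, uniformly in $\cG$, because $\|\eta_j\|_{L^p}\leq\|\omega_j\|_{L^p}$. Taking $\chi=\psi e^{-il\cdot x}$, $l\in S_K$, in the definition of $\Gamma$, we get
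$$
\sum_j|\omega_j-\eta_j|^2\|(\psi F^j)_K\|_{L^2(\T^3)}^2\les K^3U^2\Gamma^2\|\psi\|_{L^2(\T^3)}^2 .
$$
The left-hand side is the quadratic variation of the $L^2(\T^3)$-valued martingale with sum $(\psi Y_k^\flat)_K$. The inequalities of Burkholder and H\"older complete the proof of Proposition~\ref{cond}.
\end{proof}

\end{document}
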